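\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,geometry}

\newtheorem{df}{Definition}[section]
\newtheorem{rem}[df]{Remark}
\newtheorem{thm}[df]{Theorem}
\newtheorem{pp}[df]{Proposition}
\newtheorem{lm}[df]{Lemma}
\newtheorem{cor}[df]{Corollary}
\numberwithin{equation}{section}

\def\gg{\mathfrak g}
\def\hh{\mathfrak h}
\def\kk{\mathfrak k}
\def\ppp{\mathfrak p}
\def\qq{\mathfrak q}
\newcommand\bR{\mathbb R}
\newcommand\bC{\mathbb C}
\newcommand\bZ{\mathbb Z}
\newcommand\CH{\mathcal H}
\newcommand\CI{\mathcal I}
\newcommand\CC{\mathcal C}
\newcommand\CL{\mathcal L}
\newcommand\CP{\mathcal P}
\newcommand\CW{\mathcal W}
\newcommand\dd{\mathrm d}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Symplectic Dirac operators and the homology of unitary representations}
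\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the smooth vectors of a unitary representation have no higher homology for an abelian or reductive subgroup on which the matrix coefficients are rapidly integrable. This proves the conjecture of A.~and S.~Katok on the intermediate cohomology of Weyl chamber flows and other standard actions, and the archimedean case of Prasad's Ext-vanishing conjecture for tempered representations of the basic Gan--Gross--Prasad pairs.
\end{abstract}

\section{Introduction}

The smooth cohomology of the standard hyperbolic actions of $\bR^r$, $r\ge2$, was computed in degree one by Katok and Spatzier \cite{KSp}. A.~and S.~Katok \cite{KK} treated all degrees for automorphisms of tori. They conjectured that for every standard action, for instance a Weyl chamber flow, each smooth cocycle of degree $0<k<r$ is cohomologous to a constant one. In degrees $k\ge2$, the only other case known to us is that of products of copies of $SL(2,\bR)$, due to Ram\'irez \cite{Ra}. The cohomology with coefficients in certain spaces of distributions is studied in \cite{GGHW}.

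Prasad \cite{Pr} predicted a vanishing of the same shape for branching laws: the higher Ext groups of a Gan--Gross--Prasad pair should be zero for tempered representations. Over $p$-adic fields, this was proved by Chan and Savin \cite{CSa} for $GL_n$, where it holds for all generic representations, and by R.~Chen \cite{Ch} for classical groups. Over archimedean fields, Wu and Zhang \cite{WZ} proved it for generic representations of $GL_n$. We know of no proof for the other archimedean classical groups.

In this paper, we deduce both vanishing statements from one result, Theorem \ref{t:main}. Let $V$ be the space of smooth vectors of a unitary representation $\pi$ of an arbitrary Lie group $G$. Let $H$ be an abelian or reductive subgroup on which the matrix coefficients are rapidly integrable (Definition \ref{d:int}). We show that $H_i(H,V)=0$ for $i>0$, that $H_0(H,V)$ is Hausdorff, and that
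\[
\CL(x,y)=\int_H\langle\pi(h)x,y\rangle\,dh
\]
is a nondegenerate form on $H_0(H,V)$. The representation need not be irreducible, admissible or tempered.

Our basic estimate can be written in terms of the pair $(D^+,D^-)$ of Ciubotaru, De Martino and Meyer \cite{CDM}, who obtain Casimir inequalities from a formula for $[D^+,D^-]$ and the relation $(D^+)^*=-D^-$. We form these operators with an inner product on $\gg$ which is not invariant. A noncompact element $Y$ of $\hh$ then gives a self-adjoint operator on the polynomial module of the Weyl algebra. Its compression to the image of $D^+$ is a bounded operator $\mu(Y)$, which quantises the moment map of Kempf and Ness \cite{KN}. The Casimir inequality implies that suitable functions of the operators $\mu$, applied to $\pi(\exp Y)x$, decay in every Sobolev norm when $Y$ stays in a cone (Proposition \ref{p:decay}). Integration over these cones produces an explicit homotopy (Theorem \ref{t:homotopy}).

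Several other ingredients have precedents. Solving the cohomological equation by integration to infinity, and gaining regularity along the contracted directions, is the method of \cite{KSp}. For Anosov flows, the form $\CL$ and its radical were analysed microlocally by Guillarmou \cite{Gu}. Operator classes defined by commutators go back to \cite{Be,CM}, and the homotopy is modelled on the collating formula of \v Cech--de Rham theory.

The applications are in Sections \ref{s:abelian} and \ref{s:branching}. Theorem \ref{t:katok} is the conjecture of A.~and S.~Katok stated above, together with the fact that invariant distributions are the only obstructions in degree $r$. Theorem \ref{t:tempered} and Corollary \ref{c:ggp} give Ext-vanishing for all strongly tempered reductive pairs and for the basic Gan--Gross--Prasad pairs. Corollary \ref{c:density} gives the archimedean case of the density principle for Jacquet--Rallis orbital integrals on Lie algebras.

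Two neighbouring questions are not settled here. A.~and S.~Katok also conjectured that periodic orbits account for all the obstructions in degree $r$, and we do not prove this. Nor do we treat Bessel or Fourier--Jacobi subgroups with a nontrivial unipotent radical.

\section{Preliminaries: Sobolev spaces and the Weyl algebra}

Let $G$ be a real Lie group with Lie algebra $\gg$, let $(\pi,\CH)$ be a unitary representation of $G$, and let $V$ be the Fr\'echet space of smooth vectors. We fix a homomorphism $H\to G$ and an inner product $B$ on $\gg$ of one of the following two kinds. In both we obtain a linear map $Y\mapsto S_Y$ from a subspace $\ppp\subset\hh$ to the $B$-symmetric endomorphisms of $\gg$.
\begin{itemize}
\item[(A)] $H=\bR^r$ and the homomorphism is arbitrary. Set $K=\{1\}$ and $\ppp=\hh$. Let $S_Y$ act by $\operatorname{Re}\lambda(Y)$ on the generalised weight space of weight $\lambda$ in $\gg_\bC$. Choose $B$ so that the joint eigenspaces of the $S_Y$ are orthogonal.
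\item[(R)] $H$ is a real reductive group with Cartan decomposition $H=\exp(\ppp)K$, $K$ compact. We require that $B$ be $K$-invariant and that $S_Y=\ad Y$ be symmetric for $Y\in\ppp$. Such a form exists whenever $H$ acts algebraically on $\gg$.
\end{itemize}
Give $\hh=\kk\oplus\ppp$ a $K$-invariant inner product for which $\kk\perp\ppp$ and $\ad\ppp$ is symmetric. Let $Y_1,\dots,Y_r$ be an orthonormal basis of $\ppp$, and put $|Y|=\sum|y_j|$ for $Y=\sum y_jY_j$. Let $\qq_Y\subset\gg$ be the sum of the eigenspaces of $S_Y$ with eigenvalues $\ge0$, and let $q_Y$ be the orthogonal projection onto $\qq_Y$. Constants denoted $C$ may change from line to line, but they never depend on $Y$ or on the vectors involved.

\begin{lm}\label{l:weights}
There are constants $C_0,c$ such that for every $Y\in\ppp$:
\begin{enumerate}
\item[(a)] $|\Ad(\exp(-Y))z|\le C_0(1+|Y|)^c|z|$ for all $z\in\qq_Y$;
\item[(b)] there is $Y'\in\ppp$ with $|Y'|\le C_0$ such that $S_{Y'}$ commutes with $S_Y$ and $S_{Y'}\le-1$ on $\qq_Y^\perp$.
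\end{enumerate}
\end{lm}

\begin{proof}
Part (a) is clear in case (R). In case (A), $\Ad(\exp(-Y))$ acts on a generalised weight space by $e^{-\lambda(Y)}$ times a polynomial in $Y$.

For (b), we may conjugate by $K$ and assume that $Y$ lies in a fixed maximal abelian subspace of $\ppp$. On this subspace the eigenvalues of $S_Y$ are finitely many linear forms $\alpha$, so only finitely many sets $\{\alpha\mid\alpha(Y)<0\}$ occur. For each set, take for $Y'$ a large multiple of one element which realises it.
\end{proof}

Let $\{z_i\}$ be an orthonormal basis of $\gg$ and $L=-\sum z_i^2$. We replace $G$ by its product with a circle acting by scalars, so that one of the $z_i$ acts by $\sqrt{-1}$ and $L\ge1$. This does not change $V$. For $n\in\bZ$, let $\CH^n$ be the completion of $V$ for $\langle x,y\rangle_n=\langle L^nx,y\rangle$, and let $V^{-\infty}=\bigcup_n\CH^n$. We use the following facts from \cite{Ne,Go}. The operator $L$ is essentially self-adjoint on $V$, we have $V=\bigcap_n\CH^n$, and for $n\ge0$ the norm $\|x\|_n$ is equivalent to $\sum\|z_{i_1}\cdots z_{i_n}x\|$. By duality, $\gg$ maps $\CH^{n+1}$ continuously to $\CH^n$ for all $n\in\bZ$.

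If $Y$ acts on a vector space $E$ with real eigenvalues $a_i$, put $\rho_E(Y)=\frac12\sum|a_i|$, as in \cite{BK}. In case (A), $\rho_\hh=0$. The restricted root decomposition gives
\begin{equation}\label{e:jac}
\det\Big(\frac{\sinh\ad Y}{\ad Y}\Big|_\ppp\Big)\le\det(\cosh\ad Y|_\ppp)\le e^{\rho_\hh(Y)}.
\end{equation}
The left side is the density of the Haar measure in the coordinates $h=\exp(Y)k$.

\begin{df}\label{d:int}
We say that $\pi$ is rapidly integrable on $H$ if there is an integer $s\ge0$ such that, for every $N$,
\[
|\langle\pi(\exp Y)x,y\rangle|\le C_N\,e^{-\rho_\hh(Y)}(1+|Y|)^{-N}\|x\|_s\|y\|_s\qquad\forall Y\in\ppp,\ x,y\in V.
\]
\end{df}

This is a bound on the norm of $\pi(\exp Y):\CH^s\to\CH^{-s}$. When it holds, $\Pi x=\int_H\pi(h)x\,dh$ converges in $\CH^{-s}$, and $\CL(x,y)=\langle\Pi x,y\rangle$ is a continuous hermitian form on $V$, invariant under $H$ in each variable.

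The homology $H_i(H,V)$ is that of the complex
\begin{equation}\label{e:complex}
C_i=\Big({\bigwedge}^i\ppp\otimes V\Big)^K,\qquad\partial=\sum_j\iota(Y_j^*)\otimes Y_j,
\end{equation}
where $\iota$ denotes contraction. See \cite{BW,CSu} for its identification with smooth and Schwartz homology. We write $\Ext^i_H(V,\bC)$ for the cohomology of the continuous dual complex.

Finally, let $\CW$ be the Weyl algebra of $\gg_\bC\oplus\gg_\bC^*$, with generators $e_i,f_i$ attached to the basis $\{z_i\}$ and $[f_j,e_i]=\delta_{ij}$. It acts on $\CP=S(\gg_\bC)$, which has an inner product with $\|1\|=1$ and $e_i^*=f_i$. For an endomorphism $S$ of $\gg$, the element $\nu(S)=\sum_{i,j}B(Sz_i,z_j)e_jf_i$ acts by $S$ on $\CP^1=\gg_\bC$.

\section{Unitary representations}

\subsection{Symplectic Dirac elements}

Following \cite{CDM}, define in $U(\gg_\bC)\otimes\CW$
\[
D^+=\sum_iz_i\otimes e_i,\qquad D^-=\sum_iz_i\otimes f_i.
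\]
On $V\otimes\CP$ we have $(D^+)^*=-D^-$. We identify $V$ with $V\otimes1$ and write $\nu(S)$ for $1\otimes\nu(S)$. To a symmetric endomorphism $S$ of $\gg$ we attach the element $\Omega_S=-\sum_iz_i\,(Sz_i)$ of $U(\gg_\bC)$. Thus $\Omega_1=L$. The commutator formula and the Casimir inequality of \cite{CDM} take the following form.

\begin{pp}\label{p:comm}
For symmetric $S$, we have
\[
[[\nu(S),D^+],D^-]=\Omega_S\otimes1+\sum_{i,j}[Sz_i,z_j]\otimes e_if_j.
\]
For $x,y\in V$, it follows that $\langle\Omega_Sx,y\rangle=\langle\nu(S)D^+x,D^+y\rangle$. In particular $\|D^+x\|=\|x\|_1$, and if $q$ is an orthogonal projection of $\gg$ with $S\le Cq$, then
\begin{equation}\label{e:casimir}
\langle\Omega_Sx,x\rangle\le C\|\nu(q)D^+x\|^2.
\end{equation}
\end{pp}

\begin{proof}
By symmetry of $S$, $[\nu(S),D^+]=\sum_iSz_i\otimes e_i$. The first formula then follows from $f_je_i=e_if_j+\delta_{ij}$. Apply it to $x\otimes1$, which is killed by $D^-$, $\nu(S)$ and the $f_j$. This gives $\Omega_Sx=-D^-\nu(S)D^+x$. The rest follows by adjointness, since $D^+x\in V\otimes\CP^1$.
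\end{proof}

\subsection{The operators $\mu(Y)$}

For $Y\in\ppp$, set
\[
\mu(Y)=L^{-1}\Omega_{S_Y},\qquad\mu_j=\mu(Y_j).
\]
By Proposition \ref{p:comm}, $\langle\mu(Y)x,y\rangle_1=\langle\nu(S_Y)D^+x,D^+y\rangle$. Hence $\mu(Y)$ is a bounded self-adjoint operator on $\CH^1$, linear in $Y$. Functions of $\mu_j$ are defined by the spectral theorem in $\CH^1$. The $\mu_j$ need not commute.

For $m\in\bZ$, let $\Psi^m$ be the space of linear maps $T:V\to V$ such that $T$ and all its iterated commutators with elements of $\gg$ extend to bounded maps $\CH^{n+m}\to\CH^n$ for every $n\in\bZ$. Put $\Psi=\bigcup\Psi^m$ and $\Psi^{-\infty}=\bigcap\Psi^m$. The algebra $\Psi$ acts on $V^{-\infty}$, and
\[
\Psi^m\Psi^{m'}\subset\Psi^{m+m'},\qquad\gg\subset\Psi^1,\qquad[\gg,\Psi^m]\subset\Psi^m,\qquad[\Omega_S,\Psi^m]\subset\Psi^{m+1}.
\]
The identity $[T,L^{-1}]=L^{-1}[L,T]L^{-1}$ now gives $L^{-1}\in\Psi^{-2}$ and
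\begin{equation}\label{e:order}
\mu_j\in\Psi^0,\qquad[\mu_j,\Psi^m]\subset\Psi^{m-1}.
\end{equation}

\begin{lm}\label{l:calculus}
Let $\phi,\psi\in C^\infty(\bR)$.
\begin{enumerate}
\item[(a)] We have $\phi(\mu_j)\in\Psi^0$.
\item[(b)] If $\phi$ and $\psi$ have disjoint supports, then $\psi(\mu_j)T\phi(\mu_j)\in\Psi^{-\infty}$ for all $T\in\Psi$.
\end{enumerate}
\end{lm}

\begin{proof}
Since $\mu_j$ is bounded, we may assume that $\phi,\psi$ have compact supports. The exponential series defines $U_t=\exp(\sqrt{-1}\,t\mu_j)$ on every $\CH^n$, and for $z\in\gg$,
\begin{equation}\label{e:duhamel}
[z,U_t]=\sqrt{-1}\int_0^tU_{t-t'}[z,\mu_j]U_{t'}\,dt'.
\end{equation}
Suppose that the norm of $U_t$ on $\CH^n$ grows at most polynomially in $t$. By \eqref{e:duhamel}, so does that of $[z,U_t]$. The same growth follows on $\CH^{n+1}$, because $\|x\|_{n+1}=\|Lx\|_{n-1}\le C\sum\|z_ix\|_n$. It follows on $\CH^{n-1}$, because
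\[
U_tx=-\sum_i(z_iU_t-[z_i,U_t])z_iL^{-1}x.
\]
As $U_t$ is unitary on $\CH^1$, the growth is polynomial on every $\CH^n$. Iterating \eqref{e:duhamel} gives the same for all iterated commutators. Write $\phi(a)=\int\hat\phi(t)e^{\sqrt{-1}ta}dt$. Then $\phi(\mu_j)=\int\hat\phi(t)U_t\,dt$ with $\hat\phi$ rapidly decreasing, which proves (a).

For $F\in C_c^\infty(\bR^2)$ and $T\in\Psi^m$, put $F\langle T\rangle=\iint\hat F(t,t')U_tTU_{t'}\,dt\,dt'\in\Psi^m$. Integration by parts shows that $((a-b)F)\langle T\rangle=F\langle[\mu_j,T]\rangle$, where $a,b$ are the coordinates on $\bR^2$. Under the hypothesis of (b), the function $F_k(a,b)=\psi(a)\phi(b)(a-b)^{-k}$ is smooth for every $k$. By \eqref{e:order},
\[
\psi(\mu_j)T\phi(\mu_j)=F_k\langle(\ad\mu_j)^kT\rangle\in\Psi^{m-k}.\qedhere
\]
\end{proof}

For a closed set $F\subset\bR$, let $\CI_j(F)$ be the set of $T\in\Psi$ such that $\psi(\mu_j)\Psi T\subset\Psi^{-\infty}$ for every smooth $\psi$ whose support is disjoint from $F$. This is a two-sided ideal of $\Psi$, so it is stable under commutators with $\gg$. By Lemma \ref{l:calculus}, it contains $\phi(\mu_j)$ if $\phi$ is supported in $F$. Splitting $\psi$ by a partition of unity, we see that
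\begin{equation}\label{e:intersect}
\CI_j(F)\cap\CI_j(F')=\CI_j(F\cap F').
\end{equation}

\subsection{Casimir inequalities on cones}

Fix $\epsilon>0$ with $6\epsilon C_0\le1$, where $C_0$ is the constant of Lemma \ref{l:weights}.

\begin{df}
A pair $(\CI,\CC)$, consisting of an ideal of $\Psi$ and a cone in $\ppp$, is adapted if it is of one of the following types.
\begin{enumerate}
\item[(I)] For a subset $I\subset\{1,\dots,r\}$ and signs $\sigma_j$,
\[
\CI=\bigcap_{j\in I}\CI_j(\sigma_j[\epsilon,\infty)),\qquad\CC=\sum_{j\in I}\bR_{\ge0}\,\sigma_jY_j.
\]
\item[(II)] $\CI=\bigcap_{j=1}^r\CI_j([-2\epsilon,2\epsilon])$ and $\CC=\ppp$.
\end{enumerate}
\end{df}

\begin{lm}\label{l:casimir}
If $(\CI,\CC)$ is adapted, there are finitely many $R_j\in\Psi^0$ such that $R_j\CI\subset\Psi^{-\infty}$ and
\begin{equation}\label{e:garding}
\|w\|_1\le C\sup_{z\in\qq_Y,\,|z|\le1}\|zw\|+C\sum_j\|R_jw\|_1\qquad\forall Y\in\CC,\ w\in V.
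\end{equation}
\end{lm}

\begin{proof}
The number $\|\nu(q_Y)D^+w\|^2$ is the sum of the $\|zw\|^2$ over an orthonormal basis of $\qq_Y$. It is therefore enough to show that
\begin{equation}\label{e:garding2}
\|w\|_1^2\le C\|\nu(q_Y)D^+w\|^2+C\sum_j\|R_jw\|_1^2.
\end{equation}
This is clear for $Y=0$, as $q_0=1$.

For type (I), choose a real smooth function $\psi$ equal to $1$ on $(-\infty,\epsilon/2]$ and supported in $(-\infty,\epsilon)$. Put $R_j=\psi(\sigma_j\mu_j)$ for $j\in I$. By the spectral theorem, $\sigma_j\mu_j\ge\epsilon/2-CR_j^2$ on $\CH^1$. Since $S_Y\le C|Y|q_Y$, inequality \eqref{e:casimir} gives, for $Y\in\CC$,
\[
|Y|\Big(\frac\epsilon2\|w\|_1^2-C\sum_{j\in I}\|R_jw\|_1^2\Big)\le\langle\mu(Y)w,w\rangle_1\le C|Y|\,\|\nu(q_Y)D^+w\|^2.
\]
Dividing by $|Y|$, we obtain \eqref{e:garding2}.

For type (II), choose $\psi$ equal to $1$ on $\{|a|\ge3\epsilon\}$ and supported in $\{|a|>2\epsilon\}$, and put $R_j=\psi(\mu_j)$. Then $\pm\mu_j\ge-3\epsilon-CR_j^2$. Let $Y'$ be as in Lemma \ref{l:weights}(b). We have $3\epsilon|Y'|\le\frac12$ and $1+S_{Y'}\le Cq_Y$. By \eqref{e:casimir},
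\[
\frac12\|w\|_1^2-C\sum_j\|R_jw\|_1^2\le\langle(1+\mu(Y'))w,w\rangle_1\le C\|\nu(q_Y)D^+w\|^2.\qedhere
\]
\end{proof}

For the rest of this section, $\pi$ is rapidly integrable on $H$, and $s$ is as in Definition \ref{d:int}.

\begin{pp}\label{p:decay}
Let $(\CI,\CC)$ be adapted and $T\in\CI\cap\Psi^0$. For all $n,N\ge0$,
\[
\|T\pi(\exp Y)x\|_n\le C_{n,N}\,e^{-\rho_\hh(Y)}(1+|Y|)^{-N}\|x\|_{n+2s}\qquad\forall Y\in\CC,\ x\in V.
\]
\end{pp}

\begin{proof}
For $u\in V$, let $M_{Y,k}(u)$ be the supremum of $\|v_1\cdots v_lu\|_{-s}$ over $0\le l\le k$ and $v_i\in\qq_Y$ with $|v_i|\le1$. We claim that for every $m\ge-s$ and $Q\in\CI\cap\Psi^m$,
\begin{equation}\label{e:induction}
\|Qu\|\le C_Q\,M_{Y,m+s}(u)\qquad\forall Y\in\CC,\ u\in V.
\end{equation}
For $m=-s$, this is the continuity of $Q:\CH^{-s}\to\CH$. For $m>-s$, write $Q=\sum z_iQ_i$ with $Q_i=-z_iL^{-1}Q\in\CI\cap\Psi^{m-1}$. Then $\|Qu\|\le\sum\|Q_iu\|_1$, and we apply \eqref{e:garding} to $w=Q_iu$. Since $R_jQ_i\in\Psi^{-\infty}$, we have $\|R_jQ_iu\|_1\le C\|u\|_{-s}$. For $z\in\qq_Y$ with $|z|\le1$,
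\[
zQ_iu=Q_i(zu)+\sum_lB(z,z_l)[z_l,Q_i]u.
\]
The finitely many operators $Q_i$ and $[z_l,Q_i]$ lie in $\CI\cap\Psi^{m-1}$ and do not depend on $Y$. Also $M_{Y,m+s-1}(zu)\le M_{Y,m+s}(u)$. So \eqref{e:induction} follows by induction.

Taking $Q=z_{i_1}\cdots z_{i_n}T$, we get $\|Tu\|_n\le CM_{Y,n+s}(u)$. Now let $u=\pi(\exp Y)x$. Then
\[
v_1\cdots v_lu=\pi(\exp Y)v_1'\cdots v_l'x,\qquad v_i'=\Ad(\exp(-Y))v_i.
\]
By Lemma \ref{l:weights}(a), $\|v_1'\cdots v_l'x\|_s\le C(1+|Y|)^{cl}\|x\|_{s+l}$. Since $l\le n+s$, Definition \ref{d:int} completes the proof.
\end{proof}

\subsection{The homotopy formula}

Let $C^*(\hh,V)=\bigwedge\hh^*\otimes V$ be the Chevalley--Eilenberg complex, with differential $\dd$. It contains the relative complex $C^*(\hh,\kk;V)=\Hom_\kk(\bigwedge\ppp,V)$. We regard a cochain as a left equivariant $V$-valued differential form on $H$, so that $\dd$ is the exterior derivative.

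Pull back $\omega\in C^k(\hh,\kk;V)$ by the map $\ppp\times H\to H$, $(Y,h)\mapsto h\exp Y$. The result is equivariant in $h$. It is therefore a differential form $\hat\omega$ on $\ppp$ with values in $C^*(\hh,V)$, of total degree $k$, and $\omega\mapsto\hat\omega$ takes $\dd$ to the total differential. Explicitly, $\hat\omega_Y=\pi(\exp Y)\circ\omega\circ\bigwedge^k\theta_Y$, where $\theta_Y:\ppp\oplus\hh\to\ppp$ is given by
\begin{align*}
\theta_Y(Z,X)&=\Big(\frac{1-e^{-\ad Y}}{\ad Y}Z+e^{-\ad Y}X\Big)_\ppp\\
&=\cosh(\ad Y)\Big(\frac{\tanh\ad Y}{\ad Y}Z+X_\ppp-\tanh(\ad Y)X_\kk\Big).
\end{align*}
The map in the last bracket is bounded uniformly in $Y$, and the eigenvalues of $\cosh\ad Y$ are at least $1$. So \eqref{e:jac} gives
\begin{equation}\label{e:minors}
\Big\|{\bigwedge}^k\theta_Y\Big\|\le Ce^{\rho_\hh(Y)}.
\end{equation}
In particular, the coefficients of $\hat\omega$ decrease rapidly in the norm of $\CH^{-s}$.

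Let $\mathcal E$ be the exterior algebra on symbols $a_j^+,a_j^-$, $1\le j\le r$, of degree $-1$. Let $\mathsf b$ be its odd derivation with $\mathsf ba_j^\pm=-1$. Call a monomial $c=a_{j_1}^{\sigma_1}\cdots a_{j_l}^{\sigma_l}$ \emph{reduced} if the indices $j_i$ are distinct. We identify it with the cone $\{\sum t_i\sigma_iY_{j_i}\mid t_i\ge0\}$, oriented by $(t_1,\dots,t_l)$. Then $\mathsf bc$ is the oriented boundary of $c$. Writing the forms on $\ppp$ on the left, define
\[
J_c\,\omega=(-1)^{l(l-1)/2}\int_c\hat\omega\ \in C^{k-l}(\hh,V^{-\infty}).
\]
This is zero if $k<l$, and $J_1\omega=\omega$. Apply Stokes' theorem on $c\cap\{|Y|\le R\}$ and let $R\to\infty$. The term on $|Y|=R$ tends to zero, and we find, with coefficients in $\CH^{-s-1}$,
\[
\int_c\widehat{\dd\omega}=\int_{\mathsf bc}\hat\omega+(-1)^l\dd\int_c\hat\omega.
\]
Equivalently,
\begin{equation}\label{e:stokes}
\dd J_c-(-1)^lJ_c\,\dd=J_{\mathsf bc}.
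\end{equation}

The Lie algebra $\hh$ acts on $\Psi$ by commutators. Thus $C^*(\hh,\Psi)$ is a differential graded algebra, and $C^*(\hh,V^{-\infty})$ is a differential graded module over it. Form the graded tensor product $C^*(\hh,\Psi)\otimes\mathcal E$, with differential $\delta=\dd+\mathsf b$. On the subcomplex spanned by the elements $T\otimes c$ with $c$ reduced, put $J(T\otimes c)\omega=T\wedge J_c\omega$. By \eqref{e:stokes} and the Leibniz rule,
\begin{equation}\label{e:chain}
\dd J(\beta)-(-1)^{\deg\beta}J(\beta)\,\dd=J(\delta\beta).
\end{equation}

Choose smooth functions $\phi^+,\phi^-,\phi^0$ with sum $1$, supported in $[\epsilon,\infty)$, $(-\infty,-\epsilon]$ and $[-2\epsilon,2\epsilon]$ respectively. Put $p_j^\pm=\phi^\pm(\mu_j)$ and $p_j^0=\phi^0(\mu_j)$.

\begin{thm}\label{t:homotopy}
There are linear maps $P:C^k(\hh,\kk;V)\to C^{k-1}(\hh,V)$ such that $\|P\omega\|_n\le C_n\|\omega\|_{n+2s}$ for all $n\ge0$, and
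\[
\dd P\omega+P\dd\omega=\omega\qquad\text{if }k<r.
\]
If $\omega=Y_1^*\wedge\dots\wedge Y_r^*\otimes x$ with $x\in V^K$, then
\[
\dd P\omega=\omega\pm(\dd p_1^+\wedge\dots\wedge\dd p_r^+)\,\Pi x.
\]
\end{thm}

\begin{proof}
Put $\eta_j=p_j^+a_j^++p_j^-a_j^-$ and $\eta_j'=p_j^0a_j^-$. Since $p_j^++p_j^-+p_j^0=1$, we have
\begin{align*}
\zeta_j&:=1+\delta\eta_j=p_j^0+\dd p_j^+\,a_j^++\dd p_j^-\,a_j^-,\\
\tau_j&:=\zeta_j+\delta\eta_j'=\dd p_j^+\,(a_j^+-a_j^-).
\end{align*}
These elements are closed and of degree zero. Define
\[
\beta_1=\sum_{j=1}^r\zeta_1\cdots\zeta_{j-1}\eta_j,\qquad
\beta_2=\sum_{j=1}^r\tau_1\cdots\tau_{j-1}\eta_j'\,\zeta_{j+1}\cdots\zeta_r.
\]
Only reduced monomials occur in them, and all the operator coefficients are in $\Psi^0$. The sums telescope:
\[
\delta\beta_1=\zeta_1\cdots\zeta_r-1,\qquad\delta\beta_2=\tau_1\cdots\tau_r-\zeta_1\cdots\zeta_r.
\]
Set $P=-J(\beta_1+\beta_2)$. By \eqref{e:chain},
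\[
\dd P+P\dd=1-J(\tau_1\cdots\tau_r).
\]
The chain $\prod_j(a_j^+-a_j^-)$ is the oriented space $\ppp$. The integral $\int_\ppp\hat\omega$ is zero for $k<r$, and it equals $\Pi x$ for the cochain of degree $r$ in the statement. This proves both formulas with coefficients in $V^{-\infty}$.

It remains to show that $P\omega$ is smooth. In $\beta_1$, a symbol $a_j^\sigma$ always comes with a factor $p_j^\sigma$ or $\dd p_j^\sigma$. So the operators which multiply a cone $c$ in $\beta_1$ lie in an ideal $\CI$ such that $(\CI,c)$ is adapted of type (I).

The coefficients of $\dd p_j^+=-\dd(p_j^-+p_j^0)$ lie in both $\CI_j([\epsilon,\infty))$ and $\CI_j((-\infty,2\epsilon])$. By \eqref{e:intersect}, they lie in $\CI_j([-2\epsilon,2\epsilon])$. The same holds for $\dd p_j^-$, and hence for $\zeta_j$, $\tau_j$ and $\eta_j'$. Each term of $\beta_2$ has one such factor for every $j$, so its coefficients lie in the ideal of type (II).

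Thus every component of $P\omega$ is a finite sum of integrals $\int_c\varphi(Y)\,T\pi(\exp Y)u\,dY$, where $u$ is a component of $\omega$, where $|\varphi(Y)|\le Ce^{\rho_\hh(Y)}$ by \eqref{e:minors}, and where Proposition \ref{p:decay} applies to $T$ on $c$. These integrals converge in every $\CH^n$, with the asserted bound.
\end{proof}

\subsection{Homology}

\begin{thm}\label{t:main}
Let $H\to G$ be of kind (A) or (R), and let $\pi$ be a unitary representation of $G$ which is rapidly integrable on $H$.
\begin{enumerate}
\item[(a)] $H_i(H,V)=0$ and $\Ext^i_H(V,\bC)=0$ for all $i>0$.
\item[(b)] $H_0(H,V)$ is Hausdorff, and $\CL$ induces a nondegenerate hermitian form on it.
\item[(c)] The functionals $\CL(\,\cdot\,,y)$, $y\in V$, are weak-$*$ dense in the space $\Hom_H(V,\bC)$ of continuous invariant functionals.
\end{enumerate}
\end{thm}

\begin{proof}
We first show that if $H^l(\hh,\kk;V)=0$ for all $l<k$, then $H^k(\hh,\kk;V)\to H^k(\hh,V)$ is injective. Let $V_f$ be the $\hh$-module of vectors which are finite under the identity component $K^0$. Relative cochains take values in $V_f$. If a relative cocycle has a primitive in $C^*(\hh,V)$, averaging over $K^0$ gives one in $C^*(\hh,V_f)$. Since $V_f$ is a direct sum of finite-dimensional simple $\kk$-modules, the Hochschild--Serre spectral sequence \cite{HS} reads
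\[
E_2^{l,m}=H^l(\hh,\kk;V_f)\otimes H^m(\kk)\ \Longrightarrow\ H^{l+m}(\hh,V_f).
\]
The differentials arriving in position $(k,0)$ start in the columns $l<k$, which vanish. So the edge map is injective, as claimed.

By Theorem \ref{t:homotopy} and induction on $k$, it follows that $H^k(\hh,\kk;V)=0$ for $k<r$. It then follows that $Y_1^*\wedge\dots\wedge Y_r^*\otimes x$ is a relative coboundary whenever $x\in V^K$ and $\Pi x=0$.

As $[\ppp,\ppp]\subset\kk$, the relative differential is $\sum_j(Y_j^*\wedge)\otimes Y_j$. Contraction with the volume form therefore identifies $C^{r-i}(\hh,\kk;V)$ with $(\bigwedge^i\ppp\otimes V)^{K^0}$, and $\dd$ with $\pm\partial$. Take invariants under the finite group $K/K^0$. We find that \eqref{e:complex} is exact in positive degrees, and that $V^K\cap\ker\Pi\subset\partial C_1$. The opposite inclusion holds because $\Pi$ is $H$-invariant. Hence $\partial C_1$ is closed and is the radical of $\CL$ on $V^K$. This proves (b). All the differentials have closed images, so the dual complex is exact in positive degrees, by the open mapping and Hahn--Banach theorems. This proves (a).

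Finally, suppose that $\CL(x,y)=0$ for all $y$. The average of $x$ over $K$ then lies in $\partial C_1\subset\ppp V$, so every element of $\Hom_H(V,\bC)$ kills $x$. Part (c) follows by the bipolar theorem.
\end{proof}

\begin{rem}
The exponent $\rho_\hh$ in Definition \ref{d:int} is the critical one. For $H=G=SL(2,\bR)$, the $K$-finite matrix coefficients of the discrete series of lowest weight $2$ are $O(e^{-\rho_\hh(Y)})$, and $H_1(H,V)=\bC$.
\end{rem}

\subsection{An example: one-parameter groups}

Let $H=\bR$ with generator $Y$, and write $p=\phi^+(\mu(Y))$. Here $\beta_1+\beta_2=pa^++(1-p)a^-$. For $\omega=Y^*\otimes x$, we get
\[
P\omega=(1-p)\int_{-\infty}^0\pi(\exp tY)x\,dt-p\int_0^\infty\pi(\exp tY)x\,dt,\qquad YP\omega=x-[Y,p]\,\Pi x.
\]
In general the two integrals are only distribution vectors, and the factors $1-p$ and $p$ remove their singularities.

\section{Abelian actions}\label{s:abelian}

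In case (A) the relative and absolute complexes coincide, so $P$ itself solves the coboundary equation.

\begin{cor}\label{c:abelian}
Suppose that $\pi$ is rapidly integrable on $H=\bR^r$. Every cocycle $\om$ in $C^k(\hh,V)$ with $k<r$ equals $\dd P\om$. The same holds for $k=r$ if and only if the coefficient $x$ of $\om$ satisfies $\CL(x,x)=0$. The map $P$ loses at most $2s$ derivatives.
\end{cor}

\begin{proof}
The number $\CL(x,x)$ is the value at $0$ of the Fourier transform of an integrable positive definite function, so it is nonnegative. By the Cauchy--Schwarz inequality, $\CL(x,x)=0$ if and only if $\Pi x=0$. Now use Theorem \ref{t:homotopy} and the invariance of $\Pi$.
\end{proof}

The standard actions of \cite{KSp,KK} come from three families of actions of $H=\bR^r$ on compact manifolds $X$. In the first two, $G_0$ is a connected semisimple group with finite centre and no compact factors, $\Gamma\subset G_0$ is an irreducible cocompact lattice, and $H$ is a connected subgroup of a maximal split torus of $G_0$, acting by translations.
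\begin{enumerate}
\item $X=\Gamma\backslash G_0$.
\item $X=(\Gamma\ltimes\bZ^m)\backslash(G_0\ltimes\bR^m)$, for a nontrivial representation of $G_0$ on $\bR^m$ such that $\Gamma$ preserves $\bZ^m$ and is irreducible on $\mathbb Q^m$.
\item $X$ is the suspension of an action of $\bZ^r$ by automorphisms of a compact nilmanifold $\Lambda\backslash N$, in which every nonzero element is ergodic.
\end{enumerate}
We also allow the quotient of $X$ by a compact Lie group acting smoothly and freely and commuting with $H$. This includes the Weyl chamber flows and their twisted versions.

\begin{thm}\label{t:katok}
For each of these actions, $H^k(\hh,C^\infty(X))=\bigwedge^k\hh^*$ for all $k<r$. That is, every smooth cocycle of degree $0<k<r$ is smoothly cohomologous to a constant one. A function $f\in C^\infty(X)$ is of the form $\sum_jY_jg_j$ with smooth $g_j$ if and only if every $H$-invariant distribution vanishes on $f$.
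\end{thm}

\begin{proof}
Both statements descend to compact quotients by averaging. The constant cocycles are nontrivial, since there is an invariant probability measure. We check that $C^\infty(X)=V_0\oplus V$, where $V_0$ satisfies the theorem and $V$ is the space of smooth vectors of a representation with exponentially decaying coefficients on $H$. Theorem \ref{t:main} then applies to $V$.

We use the following fact \cite[\S3]{KSp}, \cite[\S3]{KM}. If no simple factor of $G_0$ has almost invariant vectors in a unitary representation, then its matrix coefficients satisfy $|\langle\pi(\exp Y)x,y\rangle|\le Ce^{-\kappa|Y|}\|x\|_s\|y\|_s$ for some $\kappa>0$ and some $s$.

In family 1, take $V_0=\bC$ and $\CH=L^2_0(X)$. No simple factor has almost invariant vectors, by the strong spectral gap theorem for irreducible lattices \cite{KSa}.

In family 2, take $V_0=C^\infty(\Gamma\backslash G_0)$, and let $\CH$ be its orthogonal complement. The spectral measure of $\bR^m$ on $\CH$ is carried by the $G_0$-orbits of the nonzero points of the dual lattice. For a simple factor $G_1$, decompose the dual of $\bR^m$ into $G_0$-modules $E_0\oplus E_1$, with $E_0$ the $G_1$-fixed vectors. If $E_0$ contained a nonzero lattice point, $G_1$ would act trivially, by irreducibility. As $\Gamma G_1$ is dense in $G_0$, the connected group $G_0$ would then preserve $\bZ^m$ and act trivially, which is excluded. So the spectral measure projects to $\mathbb P(E_1)$. Almost invariant vectors for $G_1$ would give a $G_1$-invariant probability measure on $\mathbb P(E_1)$. By Poincar\'e recurrence for unipotent one-parameter subgroups, such a measure is carried by $G_1$-fixed lines, and there are none.

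In family 3, we pass to a subgroup of finite index, which replaces $X$ by a finite normal cover. We may then assume that the action lies in the identity component of its Zariski closure in $\operatorname{Aut}(N)$. This is a connected abelian Lie group, so the action extends to $\bR^r\to\operatorname{Aut}(N)$. Thus $X$ is a homogeneous space of $G=\bR^r\ltimes N$. Take $V_0=C^\infty(\bR^r/\bZ^r)$, for which the theorem is the computation of the de Rham cohomology of a torus. Its complement consists of the functions with mean zero on every fibre $\Lambda\backslash N$. Their correlations decay exponentially in terms of H\"older norms \cite{GS}, hence in terms of a Sobolev norm.
\end{proof}

\section{Branching laws}\label{s:branching}

\subsection{Tempered representations}

Let $G$ be the group of real points of a reductive algebraic group and $H$ a reductive algebraic subgroup, or finite covers of these. Let $\Xi_G$ be Harish-Chandra's function. By \cite{CHH,Su} and Harish-Chandra's estimate, there are $s,c$ such that every tempered unitary representation of $G$ satisfies
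\begin{equation}\label{e:tempered}
|\langle\pi(\exp Y)x,y\rangle|\le C\,\Xi_G(\exp Y)\|x\|_s\|y\|_s\le C(1+|Y|)^ce^{-\rho_\gg(Y)/2}\|x\|_s\|y\|_s.
\end{equation}
The pair $(G,H)$ is \emph{strongly tempered} if $\rho_\gg>2\rho_\hh$ on $\ppp\setminus\{0\}$. This is the condition that $\Xi_G$ be integrable on $H$, cf.\ \cite{SV}. We do not assume that $G/H$ is spherical.

\begin{thm}\label{t:tempered}
Let $(G,H)$ be strongly tempered and let $\pi$ be tempered. Then $H_i(H,V)=0$ and $\Ext^i_H(V,\bC)=0$ for $i>0$, and $H_0(H,V)$ is Hausdorff. Moreover, $\Hom_H(V,\bC)\ne0$ if and only if $\CL\ne0$.
\end{thm}

\begin{proof}
By homogeneity and compactness, $\frac12\rho_\gg(Y)-\rho_\hh(Y)\ge\kappa|Y|$ for some $\kappa>0$. So \eqref{e:tempered} shows that $\pi$ is rapidly integrable, and Theorem \ref{t:main} applies.
\end{proof}

The last assertion was known for $p$-adic wavefront spherical varieties \cite{SV}, and for the archimedean unitary and orthogonal Bessel models \cite{BP,Lu}.

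We shall also need an estimate for Schwartz functions on a Euclidean space $E$. For a symmetric endomorphism $Y$ of $E$,
\begin{equation}\label{e:schwartz}
e^{-\tr Y/2}\int_E|f(e^{-Y}v)g(v)|\,dv\le Ce^{-\rho_E(Y)}\|f\|_s\|g\|_s,
\end{equation}
where $\|\cdot\|_s$ is a suitable Sobolev norm of the Schr\"odinger representation. Indeed, bound $|f|$ and $|g|$ by multiples of $\prod(1+v_i^2)^{-1}$ in an orthonormal eigenbasis of $Y$. An eigenvalue $a$ then contributes a factor at most $Ce^{-a/2}\min(1,e^a)=Ce^{-|a|/2}$.

\begin{cor}\label{c:ggp}
Let $V_1,V_2$ be the smooth vectors of irreducible tempered representations.
\begin{enumerate}
\item[(a)] Let $H\subset H'$ be one of $SO(p,q)\subset SO(p+1,q)$, $SO(n,\bC)\subset SO(n+1,\bC)$, $U(p,q)\subset U(p+1,q)$, or $GL(n,F)\subset GL(n+1,F)$ with $F=\bR,\bC$. If $V_1$ is a representation of $H'$ and $V_2$ one of $H$, then $\Ext^i_H(V_1\widehat\otimes V_2,\bC)=0$ for $i>0$.
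\item[(b)] Let $H$ be $U(p,q)$, $Mp(2n,\bR)$ or $Sp(2n,\bC)$, and let $\mathcal S$ be its Weil representation on Schwartz functions. If $V_1,V_2$ are representations of $H$, then $\Ext^i_H(V_1\widehat\otimes V_2\widehat\otimes\mathcal S,\bC)=0$ for $i>0$.
\end{enumerate}
In both cases the higher homology vanishes as well, so the Euler--Poincar\'e characteristic equals the multiplicity.
\end{cor}

\begin{proof}
For (a), take $G=H'\times H$ with $H$ embedded diagonally. As an $H$-module, $\gg=\hh\oplus\hh\oplus\hh'/\hh$. The last summand is a faithful $\hh$-module, so the pair is strongly tempered.

For (b), let $W$ be the underlying real symplectic space, and take $G=H\times H\times(H\ltimes\operatorname{Heis}(W))$. The smooth vectors of the tensor product are $V_1\widehat\otimes V_2\widehat\otimes\mathcal S$. After conjugation by a maximal compact subgroup of $Sp(W)$, an element $Y\in\ppp$ preserves a fixed Lagrangian decomposition and acts diagonally. By \eqref{e:schwartz}, the coefficients of $\mathcal S$ are $O(e^{-\rho_W(Y)/2})$. With \eqref{e:tempered}, those of the tensor product are $O((1+|Y|)^ce^{-\rho_\hh(Y)-\rho_W(Y)/2})$, in terms of fixed Sobolev norms. As $W$ is faithful, Theorem \ref{t:main} applies.
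\end{proof}

\subsection{Orbital integrals}

Let $H$ be a reductive algebraic group acting algebraically and linearly on a real vector space $E$, preserving Lebesgue measure. Let $\chi$ be a unitary character of $H$. Let $H$ act on the Schwartz space $\mathcal S(E)$ by $(\pi(h)f)(v)=\chi(h)f(h^{-1}v)$, and put
\[
O(v,f)=\int_H\chi(h)f(h^{-1}v)\,dh.
\]

\begin{cor}\label{c:density}
Suppose that $\rho_E>\rho_\hh$ on $\ppp\setminus\{0\}$. For $f\in\mathcal S(E)$, the integral $O(v,f)$ converges for almost all $v$. If it vanishes for almost all $v$, then every element of $\Hom_H(\mathcal S(E),\bC)$ vanishes on $f$. Moreover, $H_i(H,\mathcal S(E))=0$ for $i>0$.
\end{cor}

\begin{proof}
The space $\mathcal S(E)$ consists of the smooth vectors of $L^2(E)$ under $G=H\ltimes\operatorname{Heis}(E\oplus E^*)$. By \eqref{e:schwartz}, this representation is rapidly integrable on $H$, and Fubini's theorem gives $\CL(f,g)=\int_EO(v,f)\overline{g(v)}\,dv$. Now apply Theorem \ref{t:main}.
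\end{proof}

The hypothesis holds for the conjugation actions of $GL(n,\bR)$ on $\mathfrak{gl}(n+1,\bR)$ and of $U(p,q)$ on $\mathfrak u(p+1,q)$, because $E$ is then the sum of $\hh$ and a faithful module. So the regular semisimple Jacquet--Rallis orbital integrals span a weak-$*$ dense subspace of the equivariant tempered distributions. This is the archimedean form of the density principle conjectured by W.~Zhang \cite{Zh}.

\end{document}
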